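# Locally connected boundaries of Coxeter groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which Coxeter groups have locally connected CAT(0) boundary. The answer is a condition on the presentation graph and does not depend on the CAT(0) space. For right-angled groups this proves the 2007 conjecture of Mihalik, Ruane and Tschantz. The same method proves the conjecture of Cordes and Levcovitz characterizing the Coxeter groups with connected Morse boundary.

## 1. Introduction

Let $(W,S)$ be a Coxeter system with $S$ finite, and let $m_{st}$ be the order of $st$. The *presentation graph* $\Gamma$ has vertex set $S$ and an edge joining $s\ne t$ when $m_{st}<\infty$. A set $F\subset S$ *separates* if $\Gamma\setminus F$ has at least two connected components.

For $T\subset S$, put $W_T=\langle T\rangle$ and
$$T^\perp=\{s\in S\setminus T: m_{st}=2\text{ for all }t\in T\}.$$
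The set $T$ is *spherical* if $W_T$ is finite. The *components* of $T$ are its irreducible components. Each is spherical, affine (we include the infinite dihedral group $D_\infty$), or neither, in which case we call it *indefinite*. Let $T^\infty$ be the union of the non-spherical components.

Call $F\subset S$ a **virtual factor** if $(F^\infty)^\perp$ is non-spherical. Subsets of virtual factors are virtual factors. For right-angled groups, separating virtual factors are the *virtual factor separators* of [MRT, CM].

Call $T$ **wide** if $T^\infty$ is reducible, or is affine of rank at least $3$. Call $T$ **subwide** if it lies in a wide set. The group $W$ is *wide-avoidant* in the sense of [CL] exactly when $S$ is not wide and no subwide set separates.

### Previous results

One-ended hyperbolic groups have locally connected boundary [BM, Sw]. For CAT(0) groups, certain splittings obstruct local connectivity (Mihalik–Ruane [MR]). Hruska and Ruane [HR] showed that these are the only obstruction for groups with isolated flats.

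Mihalik, Ruane and Tschantz [MRT] conjectured that a one-ended right-angled Coxeter group with no $D_\infty$ direct factor has locally connected boundary if and only if no virtual factor separates. They proved necessity. They also proved sufficiency when, in addition, no wide set separates. Camp and Mihalik [CM] proved the conjecture for right-angled groups with no $\mathbb Z^3$ subgroup.

Cordes and Levcovitz [CL, Conjecture 1.1] conjectured that the Morse boundary $\partial_*W$ is non-empty and connected if and only if $W$ is one-ended and wide-avoidant. They proved necessity and the right-angled case. They also proved sufficiency for affine-free groups under a stronger hypothesis, wide-spherical-avoidance, and asked whether that result extends to visual boundaries. Morse geodesics in all Coxeter groups are characterized in [C+], and the affine-free hypothesis has since been removed [CKR]. Mu [Mu] proved a related theorem for coned-off Cayley graphs of right-angled groups.

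### New results

**Theorem A.** *Let a Coxeter group $W$ act properly and cocompactly by isometries on a proper CAT(0) space $X$.*

1. *If $W$ is infinite and irreducible, then $\partial X$ is connected and locally connected if and only if no virtual factor separates.*
2. *In general, $\partial X$ is locally connected if and only if every irreducible factor of $(W,S)$ either is $D_\infty$ or has no separating virtual factor.*

This proves the Mihalik–Ruane–Tschantz conjecture, extends it to all Coxeter groups, and answers the question of Cordes and Levcovitz. In particular, local connectivity of $\partial X$ depends only on $W$. It holds, for example, whenever all $m_{st}$ are finite.

**Theorem B.** *For a Coxeter group $W$ the following are equivalent.*

1. *$\partial_*W$ is non-empty and connected.*
2. *$W$ is one-ended and wide-avoidant.*
3. *$\partial_*W$ is non-empty, path connected and locally path connected.*

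### Method

The papers [MRT, CM, CL] fill the space between two rays by a planar diagram made of *fans*. When a wide set separates, such a diagram must travel through product regions. Its speed in each factor must then be controlled, which Camp and Mihalik do for two factors.

We also use fans, but we follow a single vertex at which connectivity fails. We push this vertex until the word it traces becomes recurrent in a set $T$. If $T^\perp$ is non-spherical, we can push it out of its $W_T$-coset. If $T^\perp$ is spherical, CAT(0) geodesics can almost be extended within the coset, and we steer the vertex along such an extension. Steering fails only if the vertex leaves the coset, and then we try again at a larger scale. A pigeonhole argument bounds the number of attempts. This gives a power saving in the error, so the total drift in direction is summable.

## 2. Recurrent words

We work in the Cayley graph, with metric $d$ and $|w|=d(1,w)$. The *support* of a word or path is its set of letters. We use the following standard facts [AB, BB, D].

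**(F1)** Each reflection has a *wall*, which divides $W$ into two convex half-spaces. Let $\mathcal W(u,v)$ be the set of walls separating $u$ from $v$, and put $\mathcal W(v)=\mathcal W(1,v)$. A geodesic from $u$ to $v$ crosses exactly the walls of $\mathcal W(u,v)$, once each. If the wall of a reflection $\sigma$ is among them, then $d(u,\sigma v)<d(u,v)$. Two walls *cross* if all four intersections of their half-spaces are non-empty. They then meet in the Davis complex, and their roots satisfy $|B(\alpha,\beta)|<1$ for the usual bilinear form $B$.

**(F2)** Write $u\le v$ if $\mathcal W(u)\subset\mathcal W(v)$, that is, if $u$ lies on a geodesic from $1$ to $v$. The descent set $D(v)=\{s\in S:vs<v\}$ is spherical. The other letters are the *ascents* of $v$. If $s,t$ are ascents, then $v\le vu$ for all $u\in W_{\{s,t\}}$.

**(F3)** A coset $R=gW_T$ is a *residue of type $T$*. It is convex and has a nearest-point projection $\pi_R$. The point $\pi_R(u)$ lies on a geodesic from $u$ to any given point of $R$. If $\mathcal W(R)$ is the set of walls separating two points of $R$, then
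$$\mathcal W(\pi_Ru,\pi_Rv)=\mathcal W(u,v)\cap\mathcal W(R).$$
In particular, geodesics project to geodesics. If $R'\subset R$ is a residue, then $\pi_{R'}=\pi_{R'}\pi_R$.

**(F4)** If $p\in W_T$ and $r\in W_{T^\perp}$, then $\mathcal W(z,zpr)=\mathcal W(z,zp)\sqcup\mathcal W(z,zr)$. So $zpr\ge z$ if and only if $zp\ge z$ and $zr\ge z$.

A word is **$(T,n)$-recurrent** if it is a concatenation of $n$ words, called *blocks*, each with support exactly $T$. An element is $(T,n)$-recurrent if one of its reduced words is. The supports of the suffixes of a word $\mathbf u$ are nested. Hence there is a largest set $T$, possibly empty, such that $\mathbf u$ has a $(T,n)$-recurrent suffix. Denote it by $\operatorname{rec}_n(\mathbf u)$.

**Lemma 2.1.**

(a) *A sequence of $n^{|S|}$ non-empty words contains $n$ consecutive runs of words, all with the same support.*

(b) *If $\mathbf u_j$ contains a letter outside $\operatorname{rec}_n(\mathbf u_1\cdots\mathbf u_{j-1})$ for $1\le j\le k$, then $k<(n+1)^{|S|}$.*

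*Proof.* (a) Cut the sequence into $n$ equal runs. Either they all have the support of the whole sequence, or we pass to a run of smaller support and repeat. The second alternative occurs fewer than $|S|$ times.

(b) Otherwise there are $n+1$ consecutive runs with a common support $J$. The first word $\mathbf u_j$ of the last run has support in $J\subset\operatorname{rec}_n(\mathbf u_1\cdots\mathbf u_{j-1})$, a contradiction. ∎

The *small roots* form the least set of roots that contains the simple roots $\alpha_s$, and contains $s\beta$ whenever it contains $\beta$ and $-1<B(\beta,\alpha_s)<0$. This set is finite by Brink–Howlett [BrH]; see [BB, §4.7]. Fix $n_0$ larger than its cardinality and larger than the length of every element of every finite $W_T$. If a $(T,n_0)$-recurrent element exists, then $T=T^\infty$.

Say that $z$ **ends in $T$** if $y^{-1}z$ is $(T,n_0)$-recurrent for some $y\le z$. Every element ends in $\emptyset$. Rearranging commuting letters shows:

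> If $z$ ends in $T$, then every $v\in zW_{T\cup T^\perp}$ with $v\ge z$ ends in $T$, and in every union of components of $T$.

We use this without further comment.

**Lemma 2.2.** *If $z$ ends in $T$, then $D(z)\subset T\cup T^\perp$.*

*Proof.* Let $k\in D(z)\setminus T$. With $y$ as above, write $z^{-1}y=s_1\cdots s_m$ as a reduced $(T,n_0)$-recurrent word, and put $u_j=s_1\cdots s_j$. The wall of $k$ separates $\{1,u_m\}$ from $\{k,z^{-1}\}$. The wall between $u_{j-1}$ and $u_j$ separates $\{1,k\}$ from $\{u_m,z^{-1}\}$. So these walls cross. The root $u_{j-1}\alpha_{s_j}$ is a non-negative combination of the $\alpha_t$ with $t\in T$. Therefore
$$c_j=-B(\alpha_k,u_{j-1}\alpha_{s_j})\in[0,1).$$

The roots $\beta_j=u_j^{-1}\alpha_k$ satisfy $\beta_j=\beta_{j-1}+2c_j\alpha_{s_j}$. Thus they are all small, and their coefficients are non-decreasing in $j$. By the choice of $n_0$, the sequence is constant throughout some block. That root $\beta_j$ is fixed by $W_T$, so it equals $\alpha_k$. Hence $k\in T^\perp$. ∎

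**Lemma 2.3.** *Let $P$ be irreducible and non-spherical, and let $n\ge n_0$. For every $z$ there is a $(P,n)$-recurrent $u$ with $z\le zu$ and $|u|<(n+1)^{|S|}$.*

*Proof.* Build a word $\mathbf u$ in $P$ letter by letter. While $T=\operatorname{rec}_n(\mathbf u)\ne P$, append an ascent of $z\mathbf u$ in $P\setminus T$. One exists by (F2) if $T=\emptyset$, and by Lemma 2.2 and irreducibility otherwise. Lemma 2.1(b) bounds the number of steps. ∎

**Lemma 2.4.** *Let $R=gW_T$ and $\hat R=gW_{T\cup T^\perp}$. Let $v$ lie on a geodesic from $y_0$ to $y_1$. Suppose that for each $i$, either $y_i\in\hat R$ or $\pi_R(y_i)^{-1}\pi_R(v)$ is $(T,n_0)$-recurrent. Then $v\in\hat R$.*

*Proof.* Otherwise a geodesic from $v'=\pi_{\hat R}(v)$ to $v$ starts with a letter $k\notin T\cup T^\perp$. The corresponding wall separates $v$ from $\hat R$. By convexity it also separates some $y_i$ from $\hat R$. Translate so that $y_i=1$. Then $k\in D(v')$.

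Write $v'=\pi_{\hat R}(1)\,rp$ with $r\in W_{T^\perp}$ and $p\in W_T$. Lengths add in this product, and $p=\pi_R(1)^{-1}\pi_R(v)$. So $v'$ ends in $T$, contradicting Lemma 2.2. ∎

Put $n_1=(2n_0+1)^{|S|}$.

**Lemma 2.5.** *Suppose that $n_1$ non-overlapping subpaths of a geodesic each cross a wall of a residue $R$ of type $T$. Then one of them has support in $J\cup J^\perp$ for some non-empty $J=J^\infty\subset T$.*

*Proof.* Enlarge the subpaths so that they are consecutive. Their projections to $R$ are consecutive non-trivial subpaths of a geodesic. By Lemma 2.1(a), there are $2n_0+1$ consecutive runs whose projections have a common support $J$. These projections lie in a residue $gW_J$, and $J=J^\infty$. By Lemma 2.4, every vertex of the middle run lies in $gW_{J\cup J^\perp}$. ∎

**Lemma 2.6.** *Let $R$ be a residue of irreducible non-spherical type $P$, and let $u,v\in R$. Suppose that some geodesic has $2n_0n_1$ non-overlapping subpaths of support $P$, each crossing a wall of $\mathcal W(u,v)$. Then $u^{-1}v$ is $(P,n_0)$-recurrent.*

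*Proof.* Suppose not. From a reduced word for $u^{-1}v$, repeatedly remove the shortest prefix of support $P$. This can be done fewer than $n_0$ times. Each such prefix is a word of smaller support followed by one letter. So $\mathcal W(u,v)$ is covered by the walls of fewer than $2n_0$ residues whose types are proper subsets of $P$. Lemma 2.5 applies to one of them and gives $P\subset J\cup J^\perp$ with $\emptyset\ne J\subsetneq P$. This contradicts irreducibility. ∎

We will also need the following observation:
$$\text{if } J=J^\infty \text{ is non-empty and subwide, then } J\cup J^\perp \text{ is wide.}\tag{2.1}$$
This is clear if $J$ is reducible. Otherwise $J$ lies in a component $P$ of a wide set. Either another non-spherical component of that set lies in $J^\perp$, or $P$ is affine of rank at least $3$ and $J=P$.

We quote three results.

- If $J=J^\infty$, the centralizer of $W_J$ is $W_{J^\perp}$ (Deodhar; see [CaM, Lemma 2.1]).
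- Families of pairwise crossing walls have bounded size [NR].
- The Grid Lemma of Caprace and Przytycki [CaM, Lemma 2.8] concerns two sufficiently long chains of nested half-spaces in which every wall of one chain crosses every wall of the other. It implies that the smallest parabolic subgroup containing the reflections of the first chain is irreducible, and either is affine of rank at least $3$ or has infinite centralizer.

By the first result, the walls of the first chain in the Grid Lemma are walls of a single residue of subwide type.

**Lemma 2.7.** *There is $n_2$ with the following property. Take $n_2$ non-overlapping subpaths of a geodesic, none with subwide support, and choose a wall crossed by each. Then, for any $u,v$, fewer than $n_2$ walls of $\mathcal W(u,v)$ cross all the chosen walls.*

*Proof.* Pairwise non-crossing walls separating two given vertices bound nested half-spaces. So if the statement fails for large $n_2$, Ramsey's theorem gives two long chains as in the Grid Lemma. Then at least $n_1$ chosen walls belong to a single residue of subwide type. This contradicts Lemma 2.5 and (2.1). ∎

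We choose $n_2$ so that Lemma 2.7 also holds in every Coxeter system $(W_P,P)$ with $P\subset S$.

## 3. CAT(0) estimates

Let $W$ act properly and cocompactly on a proper CAT(0) space $(X,\rho)$, and fix $o\in X$. We write $w$ for the point $wo$ and put $\|w\|=\rho(o,wo)$. Square brackets denote segments of $X$. The orbit map is a quasi-isometry. Constants $C$ and $O(\cdot)$ depend only on $(W,S)$, the action and $o$. They may change from line to line.

The first lemma is a weak form of geodesic tracking; compare [MRT, MT].

**Lemma 3.1.** *For $y,a\in W$, every point $\xi\in[y,a]$ is within $C$ of a vertex on a Cayley geodesic from $y$ to $a$. In particular, residues are uniformly quasiconvex in $X$.*

*Proof.* Let $\rho(v,\xi)\le\delta$, and suppose that the wall of a reflection $\sigma$ separates $v$ from both $y$ and $a$. An edge path from $y$ to $v$ that follows $[y,\xi]$ crosses this wall. So $\sigma$ moves some point of $[y,\xi]$ by an amount bounded in terms of $\delta$. The same holds for $[\xi,a]$. Displacement functions are convex, so $d(v,\sigma v)$ is bounded in terms of $\delta$. Hence so is the number of such walls.

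That number is half of $d(y,v)+d(v,a)-d(y,a)$. By (F1), replacing $v$ by $\sigma v$ decreases it. Starting with an orbit point nearest to $\xi$, we reach a Cayley geodesic after boundedly many moves of bounded size. ∎

Monod's splitting theorem [Mo, Corollary 10] says the following. If $G_1\times\dots\times G_k$ acts on a proper CAT(0) space without a fixed point at infinity, then it preserves a non-empty closed convex subspace that splits equivariantly as a product of $G_i$-spaces.

A finitely generated subgroup of $W$ with finite centralizer fixes no point of $\partial X$. Otherwise its generators would have bounded displacement along a ray, and infinitely many elements of $W$ would conjugate them to the same tuple.

**Lemma 3.2.** *If $P$ is irreducible and non-spherical, $p\in W_P$ and $r\in W_{P^\perp}$, then*
$$\|pr\|=\sqrt{\|p\|^2+\|r\|^2}+O(1).$$

*Proof.* The centralizer of $W_P\times W_{P^\perp}$ is the centre of $W_{P^\perp}$, which is finite. By Monod's theorem the formula is exact for a suitable base point. Changing the base point costs $O(1)$. ∎

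By induction, the same formula holds for products of several irreducible non-spherical factors.

The next lemma says that after a recurrent word in an indefinite factor, only the distance travelled in that factor matters.

**Lemma 3.3.** *There is $n_3\ge n_0$ with the following property. Let $P$ be indefinite, let $y\le z$ with $y^{-1}z$ being $(P,n_3)$-recurrent, and put $\ell=d(y,z)$. Let $a=zpr\ge z$, where $p\in W_P$ and $r\in W_{P^\perp}$. Then:*

(a) *$[o,a]$ passes within $C\ell$ of $zr_0$ for some $r_0\in W_{P^\perp}$;*

(b) *$\|zp'r\|\le\|zpr\|+\big|\|p'\|-\|p\|\big|+C\ell$ for all $p'\in W_P$.*

*Proof.* (a) Put $R=zW_P$. Choose one wall from each of the $n_3$ blocks between $y$ and $z$. Let $\mu(w)$ count the chosen walls in $\mathcal W(w)$. The function $\mu$ is $1$-Lipschitz, with $\mu(1)=0$ and $\mu(a)=n_3$.

By Lemma 3.1, there is a sequence of vertices $w\le a$ running from $1$ to $a$, with bounded steps and within $C$ of $[o,a]$. If $n_3$ is large, one of them satisfies
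$$\min\{\mu(w),\,n_3-\mu(w)\}\ge\max\{2n_0n_1,\,n_2\}.$$
By Lemma 2.6, $\pi_R(1)^{-1}\pi_R(w)$ is $(P,n_0)$-recurrent. By Lemma 2.4, $w=\pi_R(w)r_0$ with $r_0\in W_{P^\perp}$. So $d(w,zr_0)=d(\pi_Rw,z)$ is the number of walls of $R$ separating $w$ from $z$. These walls are of three kinds.

- Those in $\mathcal W(w)\setminus\mathcal W(z)$ cross every chosen wall outside $\mathcal W(w)$, as the four vertices $1,w,z,a$ show.
- Those in $\mathcal W(y)\setminus\mathcal W(w)$ cross every chosen wall in $\mathcal W(w)$, as $1,y,w,a$ show.
- The rest lie in $\mathcal W(y,z)$.

Projecting the four vertices shows that the crossings occur in $R$. The set $P$ is not subwide in $(W_P,P)$, so Lemma 2.7 applies in $R$. It gives $d(w,zr_0)\le\ell+2n_2$.

(b) By (a), $\|zpr\|\ge\|zr_0\|+\|pr_0^{-1}r\|-C\ell$. Also $\|zp'r\|\le\|zr_0\|+\|p'r_0^{-1}r\|$. Now apply Lemma 3.2. ∎

**Lemma 3.4.** *Let $P$ be irreducible and non-spherical, let $w\le a$ in $W_P$, and let $t\ge0$. There is $a'\ge a$ in $W_P$ with*
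$$\rho(a,a')\le t+C,\qquad \rho(w,a')\ge\rho(w,a)+t-C.$$

*Proof.* Suppose $P$ is indefinite. By Lemma 2.3, choose $z\ge a$ with $a^{-1}z$ of bounded length and $(P,n_3)$-recurrent. Extend it to some $a'\ge z$ in $W_P$ with $\rho(a,a')=t+O(1)$. After translating by $w^{-1}$, Lemma 3.3(a) shows that $[w,a']$ passes within $C$ of $zr_0$ for some $r_0\in W_{P^\perp}$. Lemma 3.2 then gives $\rho(w,a')\ge\rho(w,z)+\rho(z,a')-C$, as required.

Suppose $P$ is affine. Identify $W_P$ with the alcoves of its standard affine space. Fix a point $e$ inside the base alcove and put $\bar u=ue$. By the Flat Torus Theorem [BH, II.7.2] and Bieberbach's theorem, some Euclidean norm satisfies $\rho(u,u')=|\bar u-\bar u'|+O(1)$ on $W_P$.

Let $\mathcal C$ be a closed Weyl chamber of the linear part containing $\bar a-e$. Each simple root $\alpha$ of $\mathcal C$, viewed as a linear form, satisfies $\alpha(\bar a-\bar w)\ge-C$. Otherwise a wall parallel to $\ker\alpha$ would separate $w$ from both $1$ and $a$. Since $\mathcal C$ is a simplicial cone, $\bar a-\bar w$ is within $C$ of a non-zero vector $v\in\mathcal C$.

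Let $a'$ be an alcove whose closure contains $\bar a+tv/|v|$. A root that is positive on $\bar a-e$ is non-negative on $v$. Hence $\mathcal W(a)\subset\mathcal W(a')$. Both estimates follow from the choice of $v$. ∎

**Proposition 3.5.** *Let $T=T^\infty$ be non-empty, with $T^\perp$ spherical. For every $z\in W$ and $L\ge1$ there is $a'\in zW_T$ with $a'\ge z$ and*
$$\rho(z,a')\le L+C\sqrt L,\qquad \|a'\|\ge\|z\|+L-C\sqrt L.$$

*Proof.* We may assume $L$ is large. Put $\lambda=\sqrt L$, $R=zW_T$ and $g=\pi_R(1)$. Let $P_1,\dots,P_m$ be the components of $T$, and write $z=gz_1\cdots z_m$ with $z_i\in W_{P_i}$.

By Lemma 2.3, extend each $z_i$ to some $a_i\ge z_i$ by $\lceil M\lambda\rceil$ blocks of support $P_i$ and bounded length. Here $M$ is a large constant. Then $a=ga_1\cdots a_m$ satisfies $a\ge z$ and $\|a\|\ge\lambda$. Let $\xi\in[o,a]$ be at distance $\lambda$ from $a$. By Lemma 3.1, choose $w\le a$ within $C$ of $\xi$.

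Write $\pi_R(w)=gw_1\cdots w_m$. Then $w_i\le a_i$ and $d(w_i,a_i)\le d(w,a)\le C\lambda$, with $C$ independent of $M$. Fix $M\ge C+2n_0n_1$. Then $\mathcal W(w_i)$ contains walls from at least $2n_0n_1$ of the added blocks. By Lemma 2.6, each $w_i$ is $(P_i,n_0)$-recurrent, so their product is $(T,n_0)$-recurrent. Lemma 2.4 gives $w\in gW_{T\cup T^\perp}$. Since $T^\perp$ is spherical, $\pi_R(w)$ is within $C$ of $\xi$.

By Lemma 3.2, $\rho(w_i,a_i)=\lambda\theta_i+O(1)$ for a unit vector $(\theta_i)$ with non-negative entries. Apply Lemma 3.4 in each factor with $t=L\theta_i$, and put $a'=ga_1'\cdots a_m'\ge a$. By Lemma 3.2 again,
$$L':=\rho(a,a')\le L+C,\qquad \rho(\xi,a')\ge\lambda+L-C.$$
In particular $L'=L+O(1)$.

Let $\gamma$ be the unit speed segment from $a$ to $o$. The CAT(0) inequality says that $f(t)=\rho(\gamma(t),a')^2-t^2$ is convex. We have $f(0)=L'^2$ and
$$\frac{f(\lambda)-f(0)}{\lambda}\ge 2L'-\frac{C(\lambda+L')}{\lambda}\ge2(L'-C\sqrt L).$$
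Evaluating $f$ at $\|a\|\ge\lambda$ gives $\|a'\|\ge\|a\|+L'-C\sqrt L$. Since $\rho(z,a)\le C\sqrt L$, the result follows. ∎

## 4. Colourings

In this section and the next, **$S$ is indefinite**.

By Lemma 2.3, choose for each $z$ an element $\tau(z)\ge z$ such that $z^{-1}\tau(z)$ is $(S,n_3)$-recurrent and has bounded length. By Lemma 3.3(a), $[o,a]$ passes within $C$ of $z$ whenever $a\ge\tau(z)$. So the ray to any limit point of the sequence $\tau^j(z)$ passes within $C$ of every term. Therefore the limit
$$\omega(z)=\lim_j\tau^j(z)\in\partial X$$
exists, and the ray from $o$ to $\omega(z)$ passes within $C$ of $z$.

A **colouring** is a function $c$ on $W$ with $c\circ\tau=c$. Any function of $\omega$ is an example. Fix a colouring, and call $z$ **bad** if $c(zs)\ne c(z)$ for some ascent $s$ of $z$. An edge path whose ends have different colours contains a bad vertex. No constant below depends on $c$.

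For a bad vertex $z$, with $s$ as above, its *standard path* runs geodesically from $\tau(z)$ down to $z$ and then up through $zs$ to $\tau(zs)$. It has bounded length, and its vertices are all $\ge z$. Its ends have different colours and lie outside $zW_U$ for every $U\subsetneq S$.

Let $s_0,\dots,s_k$ be a path in $\Gamma$ consisting of ascents of $v$. The associated **fan** at $v$ is the edge path from $vs_0$ to $vs_k$ that runs around each polygon $vW_{\{s_{j-1},s_j\}}$ in turn, avoiding $v$. Its vertices are $>v$ and within $C$ of $v$.

**Lemma 4.1.** *Let $U=P\sqcup Z\subsetneq S$ with $Z\subset P^\perp$. Let $z$ be bad and put $R=zW_U$. Suppose that for every $v\in R$ with $v\ge z$, we have $U\cup D(v)\ne S$ and no subset of $Z\cup D(v)$ separates.*

*Then for every $L\ge0$ there is a bad $z'\ge z$ with $d(z,z')\le C(L+1)$ such that either $z'\notin R$, or*
$$z'=zpr,\qquad p\in W_P,\quad r\in W_Z,\quad \|p\|=L+O(1),\quad |r|\le C.\tag{4.1}$$

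*Proof.* We recolour the vertices $v\ge z$. If $v\in R$, choose an ascent $q_v\notin U$ and put $c'(v)=c(vq_v)$. Otherwise put $c'(v)=c(v)$. For $v=zpr\in R$, call $p$ and $r$ its $P$- and $Z$-coordinates.

Let $C_0$ bound the lengths of standard paths. Call an edge $(v,vs)$ with $z\le v<vs$ *active* if $c'(v)\ne c'(vs)$ and each of its ends in $R$ has $Z$-coordinate of length at most $C_0$. The standard path of $z$ contains an active edge.

Let $(v,vs)$ be active, with $v\in R$. Then $c'(vq_v)=c'(v)\ne c'(vs)$. Choose a simple path in $\Gamma$ from $s$ to $q_v$ avoiding $(Z\cup D(v))\setminus\{s\}$, and take its fan at $v$. The only letter of $Z$ that can occur is $s$. So each vertex of the fan in $R$ has the $Z$-coordinate of $v$ or, if $s\in Z$, possibly that of $vs$. Hence the fan contains an active edge. Its lower end $v'$ satisfies $v'>v$ and $d(v,v')\le C$.

Repeat this step until the active edge $(v,vs)$ first has $v\notin R$, or $v$ has $P$-coordinate with $\|p\|\ge L$. This must happen, since $v$ increases strictly and its $Z$-coordinate stays bounded. The steps are bounded, so $d(z,v)\le C(L+1)$, and in the second case $\|p\|=L+O(1)$.

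If $v\notin R$, then $vs\notin R$ by convexity, so $v$ is bad. In the second case one of $v,vs$ is bad, since otherwise $c'(v)=c(v)=c(vs)=c'(vs)$. ∎

**Corollary 4.2.** *Let $z$ be bad.*

(a) *Suppose $z$ ends in $T\ne S$, and no subset of $T\cup K$ separates for any spherical $K\subset T^\perp$. Then there is a bad $z'\ge z$ outside $zW_T$ with $d(z,z')\le C$.*

(b) *Suppose no virtual factor separates and $z$ ends in an indefinite set $P$. For every $L\ge0$ there is a bad $z'\ge z$ with $d(z,z')\le C(L+1)$ that either lies outside $zW_{P\cup P^\perp}$ or satisfies (4.1) with $Z=P^\perp$.*

*Proof.* (a) Use Lemma 4.1 with $P=\emptyset$ and $Z=T$. By Lemma 2.2, $T\cup D(v)=T\cup K$ with $K\subset T^\perp$ spherical. This set is not $S$, since $S$ is irreducible and non-spherical. Take $L$ to be a constant so large that (4.1) is impossible.

(b) If $P\ne S$, use Lemma 4.1 with $Z=P^\perp$. By Lemma 2.2, $U\cup D(v)=U\ne S$. Also $Z\cup D(v)=P^\perp\cup K$ with $K\subset P$ spherical. This is a virtual factor, because its non-spherical components lie in $P^\perp$.

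If $P=S$, apply (a) repeatedly with $T=\emptyset$ until $\rho(z,z')\ge L$. This is allowed because spherical sets are virtual factors. ∎

In affine factors we must prescribe a position as well as a distance.

**Lemma 4.3.** *Suppose no virtual factor separates. Let $z$ be bad and end in a non-empty set $A$ all of whose components are affine. Let $p\in W_A$ satisfy $zp\ge z$. Then there is a bad $z'\ge z$ with $d(z,z')\le|p|+C$ that either lies outside $zW_{A\cup A^\perp}$ or lies within $C$ of $zp$.*

*Proof.* Put $U=A\cup A^\perp\ne S$ and $R=zW_U$. By Lemma 2.2, each $q\notin U$ is an ascent of each $v\in R$ with $v\ge z$. The paths used below consist of vertices $\ge z$ within $|p|+C$ of $z$. We may assume that none of those outside $R$ is bad.

*Claim.* Let $v\in R$ with $v\ge z$ and $d(z,v)\le|p|+C_0$, where $C_0$ bounds the lengths of standard paths. If $t\in A$ is an ascent of $v$ and $q\notin U$, then $c(vq)=c(vtq)$.

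Let $P$ be the component of $A$ containing $t$. Since $P\setminus\{t\}$ is spherical, $U\setminus\{t\}\subset P^\perp\cup(P\setminus\{t\})$ is a virtual factor. So there is a path $q=q_0,\dots,q_k,t$ in $\Gamma$ with all $q_j\notin U$. The fans at $v$ and $vt$ join $vq$ to $vq_k$ and $vtq$ to $vtq_k$. The polygon $vW_{\{q_k,t\}}$, with $v$ and $vt$ removed, joins $vq_k$ to $vtq_k$. These three paths avoid $R$, which proves the claim.

The two halves of the standard path of $z$ leave $R$ by edges $(v_i,v_iq_i')$, $i=1,2$, and do not return. Hence $c(v_1q_1')\ne c(v_2q_2')$. Write $v_i=zr_ip_i$ with $r_i\in W_{A^\perp}$ and $p_i\in W_A$. By (F4), the claim applies along reduced words for $p_i$ and for $p$, starting at $zr_i$. It gives
$$c(v_iq_i')=c(zr_iq_i')=c(zpr_iq_i').$$
So the vertices $zpr_1q_1'$ and $zpr_2q_2'$ have different colours. Both are $\ge zp$ and within $C$ of $zp$. The geodesics joining them to $zp$ contain the required bad vertex. ∎

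## 5. Pushing a bad vertex almost radially

**Proposition 5.1.** *Suppose no virtual factor separates. There is $\kappa\ge1$ such that, for every colouring, every bad $x$ and every $\Lambda\ge2$, there is a bad $x'>x$ with*
$$d(x,x')\le\Lambda^\kappa,\qquad \|x'\|-\|x\|\ge\max\{1,\ (1-\Lambda^{-1})\rho(x,x')\}.\tag{5.1}$$

*Proof.* We construct bad vertices $x=z_0<z_1<\cdots$ and reduced words $\mathbf u_j$ for $z_{j-1}^{-1}z_j$. Given $z=z_j$, put
$$\ell=d(x,z)+1,\qquad T=\operatorname{rec}_{n_3}(\mathbf u_1\cdots\mathbf u_j).$$
Then $z$ ends in $T$, and $T=T^\infty$.

*Claim.* There is a bad $z'\ge z$ with $d(z,z')\le C\Lambda^2\ell$ such that either $z'\notin zW_T$, or $x'=z'$ satisfies the second inequality of (5.1).

The claim implies the proposition. In the first case put $z_{j+1}=z'$ and continue, and in the second case stop. By Lemma 2.1(b), we stop within $(n_3+1)^{|S|}$ steps. Each step multiplies $\ell$ by at most $C\Lambda^2$, which gives the first inequality of (5.1).

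To prove the claim, suppose first that $T^\perp$ is non-spherical. For spherical $K\subset T^\perp$ we have $(T\cup K)^\infty=T$, so $T\cup K$ is a virtual factor. Corollary 4.2(a) provides $z'$.

Now suppose that $T^\perp$ is spherical, so that $T\ne\emptyset$. Put $L=M\Lambda^2\ell$, where the constant $M$ is chosen below. Let $P_1,\dots,P_m$ be the components of $T$. Proposition 3.5 provides a target $a=zp_1\cdots p_m\ge z$, with $p_i\in W_{P_i}$ and
$$\rho(z,a)\le L+C\sqrt L,\qquad \|a\|\ge\|z\|+L-C\sqrt L.$$

We move the bad vertex in stages. If $T$ has affine components, first apply Lemma 4.3 to their union and the product of the corresponding $p_i$. Then apply Corollary 4.2(b) to each indefinite component $P_i$ in turn, with distance $\|p_i\|$. All the resulting vertices are $\ge z$ and within $CL$ of $z$. If one of them is outside $zW_T$, we stop and take it as $z'$.

Otherwise all the stages can be carried out, and each changes the other coordinates by a bounded amount. We arrive at a bad vertex $z'=zp_1'\cdots p_m'\ge z$ with
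$$d(p_i,p_i')\le C\quad(P_i\text{ affine}),\qquad \|p_i'\|=\|p_i\|+O(1)\quad(P_i\text{ indefinite}).$$
By Lemma 3.2, $\rho(z,z')\le\rho(z,a)+C$.

For each $i$ there is $y_i\le z$ such that $y_i^{-1}z$ is $(P_i,n_3)$-recurrent of length at most $\ell$. Starting from $z'$, replace the indefinite coordinates $p_i'$ by $p_i$ one at a time. By (F4), each intermediate element is $\ge z$. By Lemma 3.3(b), each replacement increases $\|\cdot\|$ by at most $C\ell$. The final element is within $C$ of $a$. Hence $\|a\|\le\|z'\|+C\ell$.

Since $\rho(x,z)\le C\ell$, we obtain
$$\rho(x,z')\le L+C(\sqrt L+\ell),\qquad \|z'\|-\|x\|\ge L-C(\sqrt L+\ell),$$
with $C$ independent of $M$. Finally, $(\sqrt L+\ell)/L\le2/(\Lambda\sqrt M)$. A large choice of $M$ proves the claim. ∎

## 6. Proof of Theorem A

### 6.1. From colourings to paths

Let $S$ be indefinite, fix a metric on the compact space $\partial X$, and put
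$$\Omega(x)=\{\omega(x)\}\cup\{\omega(xs):s\text{ an ascent of }x\}.$$
A *successor rule* assigns to each $x$ a finite set of *successors* $x'>x$, in such a way that for every colouring, every bad vertex has a bad successor. The *descendants* of $x$ are $x$, its successors, their successors, and so on. Let $E(x)$ be the closure of the union of the sets $\Omega(x')$ over all descendants $x'$ of $x$.

**Lemma 6.1.** *Suppose that $\operatorname{diam}E(x')\to0$ as $|x'|\to\infty$ among the descendants of $x$. Then any two points of $\Omega(x)$ are joined by a path in $E(x)$.*

*Proof.* For any $y$, consider the equivalence relation on $\partial X$ generated by identifying the points of $\Omega(y')$, for each successor $y'$ of $y$. Colour $z$ by the class of $\omega(z)$. No successor of $y$ is bad, so $y$ is not bad. Thus any two points of $\Omega(y)$ are joined by a finite chain in which consecutive points are equal or lie in a common $\Omega(y')$.

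Assign the two given points to the ends of $[0,1]$. Subdivide the interval into at least two equal parts according to such a chain, and iterate. On an interval whose ends have equal values, make the map constant. Every other interval of the $n$-th subdivision corresponds to a descendant $x'$ with $|x'|\ge n$, and all values ever assigned in it lie in $E(x')$. So the oscillation on the intervals of the $n$-th subdivision tends uniformly to zero. The map therefore extends continuously to $[0,1]$. ∎

### 6.2. Sufficiency for indefinite groups

Suppose no virtual factor separates. Define the successors of $x$ to be the $x'>x$ satisfying (5.1) with $\Lambda=\max\{2,\|x\|^{1/(2\kappa)}\}$. This is a successor rule by Proposition 5.1.

Put $\varepsilon=1/(4\kappa)$, and let $\gamma_\zeta$ denote the unit speed geodesic from $o$ to $\zeta\in X\cup\partial X$. We claim that
$$\rho(\gamma_\zeta(t),\gamma_x(t))\le Ct\|x\|^{-\varepsilon}\qquad\text{for }\zeta\in E(x),\ 0<t\le\|x\|.\tag{6.1}$$

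We may assume that $h=\|x\|$ is large. Let $x'$ be a successor and put $h'=\|x'\|$. Then $h<h'\le h+C\sqrt h\le2h$. By (5.1), the comparison angle $\theta$ at $o$ between $x$ and $x'$ satisfies
$$4hh'\sin^2(\theta/2)=\rho(x,x')^2-(h'-h)^2\le6\Lambda^{-1}(h'-h)^2.$$
So for $t\le h$,
$$\rho(\gamma_x(t),\gamma_{x'}(t))\le2t\sin(\theta/2)\le\frac{3t(h'-h)}{h^{1+\varepsilon}}\le Ct\int_h^{h'}\frac{du}{u^{1+\varepsilon}}.$$
Along any sequence of successors, these errors sum to at most $Cth^{-\varepsilon}$. For a descendant $x''$ and $\zeta\in\Omega(x'')$, the ray $\gamma_\zeta$ passes within $C$ of $x''$. By convexity this adds at most $Ct/h$. Taking closures proves (6.1). In particular, Lemma 6.1 applies to every $x$.

Now let $\xi,\eta\in\partial X$ and $h\ge0$ satisfy $\rho(\gamma_\xi(h),\gamma_\eta(h))\le1$. Choose a bi-infinite edge path $(x_j)$ within $C$ of $\gamma_\xi[h,\infty)\cup\gamma_\eta[h,\infty)$, with ends converging to $\xi$ and $\eta$. By Lemma 6.1, $\omega(x_j)$ and $\omega(x_{j+1})$ are joined by a path in $E(x_j)$ or $E(x_{j+1})$. By (6.1), these paths converge to $\xi$ and $\eta$ at the two ends. They therefore concatenate to a path from $\xi$ to $\eta$.

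Taking $h=0$ shows that $\partial X$ is path connected. For large $h$, every point $\zeta$ of the path satisfies
$$\rho(\gamma_\zeta(t),\gamma_\xi(t))\le Cth^{-\varepsilon}\qquad(t\le h/2).\tag{6.2}$$
So the path lies in any prescribed neighbourhood of $\xi$ once $\eta$ is close enough to $\xi$. Path components of open sets are therefore open, and $\partial X$ is locally connected.

### 6.3. Necessity for indefinite groups

We adapt the argument of [MR, MRT]. Let $F$ be a separating virtual factor and put $J=F^\infty$. Then $W$ splits over $W_F$. By normal forms in amalgams, letters in different connected components of $\Gamma\setminus F$ lie in different connected components of the Cayley graph minus $W_F$.

Suppose $J=\emptyset$. Then $W$ has infinitely many ends, since the only irreducible two-ended Coxeter group is $D_\infty$ [D, §8.7]. The compact space $\partial X$ has infinitely many connected components, so it is not locally connected.

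Suppose $J\ne\emptyset$, and let $Y\subset\partial X$ be the limit set of $W_J$. For $e\in W_{J^\perp}$, the residue $eW_F$ is at finite Hausdorff distance from $W_J$. If $\zeta\notin Y$, the ray from $e$ to $\zeta$ contains a point as far from $eW_F$ as we like. For all vertices $w$ near $\zeta$, the segment $[e,w]$ passes close to that point. By quasiconvexity it then stays far from $eW_F$. So all these $w$ lie in one connected component $\chi_e(\zeta)$ of the Cayley graph minus $eW_F$. The function $\chi_e$ is locally constant on $\partial X\setminus Y$.

Choose $e_n\in W_{J^\perp}$ converging to some $\xi\in\partial X$. Since $d(e,W_J)=|e|$ for $e\in W_{J^\perp}$, quasiconvexity gives $\xi\notin Y$. Also $d(1,e_nW_F)\to\infty$. For large $n$, choose $b_n\in S\setminus F$ so that $e_nW_F$ separates $1$ from $e_nb_n$. Put $\zeta_n=\omega(e_nb_n)$. Then $\zeta_n\to\xi$, so we may assume $\zeta_n\notin Y$.

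Take a Cayley geodesic ray from $1$ through $e_nb_n$ and its $\tau$-iterates. It passes through the convex set $e_nW_F$ before $e_nb_n$ and cannot return. Hence $1\notin\chi_{e_n}(\zeta_n)$. For fixed $m$, on the other hand, the ray defining $\zeta_m$ eventually leaves the proper residue $W_{J\cup J^\perp}$. It therefore misses $e_nW_F$ for large $n$, and $1\in\chi_{e_n}(\zeta_m)$.

Thus $\zeta_m$ and $\zeta_n$ lie in different connected components of the open set $\partial X\setminus Y$ when $n$ is large compared with $m$. So $\partial X$ is not locally connected at $\xi$.

### 6.4. The remaining cases

If $S$ is irreducible affine, then $\partial X$ is a sphere of dimension $|S|-2$ by the Flat Torus Theorem. For $|S|\ge3$, the graph $\Gamma$ is complete and nothing separates. For $D_\infty$, the boundary has two points and the virtual factor $\emptyset$ separates. This completes part 1. It also shows, with §6.3, that part 2 holds for irreducible groups.

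In general $W$ has finite centre. By Monod's theorem, $\partial X$ is the join of the boundaries of spaces on which the infinite irreducible factors act properly and cocompactly. The join of non-empty compacta $A$ and $B$ is a quotient of $A\times B\times[0,1]$, and it contains $A\times B\times(0,1)$ as an open set. So it is locally connected if and only if $A$ and $B$ are. This proves part 2. ∎

## 7. Proof of Theorem B

Let $X$ be the Davis complex. For a Morse gauge $N$, let $\partial^NX\subset\partial X$ consist of the endpoints of $N$-Morse rays from $o$, with the subspace topology. Then $\partial_*W$ is the direct limit of the spaces $\partial^NX$ [CS, Co].

We use the following standard facts, in which all gauges and constants depend only on the given ones [CS; Co; CL, Lemma 2.3].

- The Morse property passes to subsegments and limits, and is invariant under quasi-isometry.
- A quasi-geodesic with ends near a Morse geodesic fellow-travels a subsegment of it and is Morse.
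- A geodesic formed by concatenating two Morse geodesics is Morse.

The next criterion is due to [CL] for affine-free groups and to [C+] in general. We include a short proof from Lemma 2.7.

**Lemma 7.1.** *For every $k$ there is a gauge $N$ such that any Cayley geodesic having no subpath of length $k$ with subwide support is $N$-Morse.*

*Proof.* It suffices to treat a segment $\gamma=(v_0,\dots,v_m)$. Put $n=k(n_2+1)$. By Lemma 2.7, given any $n$ walls of $\gamma$, fewer than $n$ walls of any $\mathcal W(u,v)$ cross them all. Let $\mu(w)$ count the walls of $\gamma$ in $\mathcal W(v_0,w)$. This function is $1$-Lipschitz, and $\mu(v_i)=i$.

Suppose $\mu(w')\ge\mu(w)+2n$. On a geodesic from $w$ to $w'$, choose $u$ with $\mu(u)=\mu(w)+n$, and put $v=v_{\mu(u)}$. We show that $d(u,v)<4n$.

A wall of $\mathcal W(u,v)$ that is not a wall of $\gamma$ separates $\gamma$ from $u$ and from one of $w,w'$. So it crosses all walls of $\gamma$ in $\mathcal W(w,u)$, or all those in $\mathcal W(u,w')$. There are thus fewer than $2n$ such walls. The walls of $\gamma$ in $\mathcal W(u,v)$ fall into two sets of equal size, according to which of $u,v$ they separate from $v_0$. Each wall of one set crosses each wall of the other, as $v_0,u,v,v_m$ show. So there are fewer than $2n$ of these too.

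Now take a quasi-geodesic edge path with ends on $\gamma$, and an integer $h>4n$. Consider a subpath of length $L$ that stays at distance at least $h$ from $\gamma$ and has ends at distance exactly $h$. By what we just proved, $\mu$ changes by less than $2n$ along each piece of length at most $h-4n$. So the distance between its ends is at most
$$4h+2n\left(\frac{L}{h-4n}+1\right).$$
If $h$ is large in terms of the quasi-geodesic constants, this bounds $L$. ∎

*Proof of Theorem B.* The implication (3)⇒(1) is trivial, and (1)⇒(2) is proved in [CL, §§3–4].

Assume (2). Then $W$ is infinite, $S$ is not wide, and no spherical or subwide set separates. The set $S^\infty$ is indefinite, since $W$ is not two-ended. If $F$ separates the presentation graph of $S^\infty$, then $F\cup(S\setminus S^\infty)$ separates $\Gamma$. So the hypotheses pass to the finite-index subgroup $W_{S^\infty}$, and we may assume that $S$ is indefinite.

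Let $x$ be bad for some colouring. As in Proposition 5.1, construct bad vertices $x=z_0<z_1<\cdots$ and words $\mathbf u_j$, and put $T=\operatorname{rec}_{n_0}(\mathbf u_1\cdots\mathbf u_j)$. If $T$ is empty or subwide, the hypotheses and (2.1) allow us to apply Corollary 4.2(a). It gives $z_{j+1}\notin z_jW_T$ at bounded distance from $z_j$. By Lemma 2.1(b), after boundedly many steps $T$ is neither empty nor subwide.

We therefore obtain a successor rule: the successors of $x$ are the $x'>x$ such that $d(x,x')\le C$ and the support of $x^{-1}x'$ is not subwide.

Suppose a Cayley geodesic from $1$ to $x$ is $N$-Morse. Continue it through a finite sequence of successors, then along at most one ascending edge, and then through $\tau$-iterates. The continuation satisfies Lemma 7.1 with a uniform $k$. So the whole ray is Morse with a gauge depending only on $N$, and it fellow-travels the CAT(0) ray with the same endpoint. This has two consequences.

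- The set $E(x)$ lies in $\partial^{N'}X$, where $N'$ depends only on $N$. In particular $\partial_*W\ne\emptyset$.
- Estimate (6.1) holds for all descendants of $x$, with $\varepsilon=1$ and a constant depending only on $N$. Hence Lemma 6.1 applies to $x$.

Let $\xi,\eta\in\partial^NX$, and repeat the construction of §6.2. The geodesics from $1$ to the vertices $x_j$ are uniformly Morse. So the resulting path from $\xi$ to $\eta$ lies in a single stratum $\partial^{N''}X$, where $N''$ depends only on $N$. It is therefore continuous in $\partial_*W$, which is thus path connected. The path also satisfies (6.2), with a constant depending on $N$.

Finally, let $O\subset\partial_*W$ be open and let $\xi\in O\cap\partial^NX$. The set $O\cap\partial^{N''}X$ is open in $\partial^{N''}X$. By (6.2), it contains the path from $\xi$ to $\eta$ for all $\eta\in\partial^NX$ close enough to $\xi$. So every path component of $O$ meets every stratum in an open set, and is open in the direct limit. Hence $\partial_*W$ is locally path connected. ∎
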